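\documentclass[oneside,english]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,babel,fullpage,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\Nu}{\mathrm{Nu}}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\Pe}{\mathrm{Pe}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\be}{\hat{\mathbf{e}}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bphi}{\boldsymbol{\phi}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

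\title{Ultimate heat transfer by natural convection past fixed obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how much heat buoyancy can carry between two flat, isothermal, no-slip plates if fixed obstacles may be placed in the fluid. Howard's bound $\Nu\lesssim\Ra^{1/2}$ holds for every arrangement of obstacles and every solution, turbulent or not. We prove that its exponent is attained. For each Prandtl number and each large Rayleigh number, we construct an array of obstacles of arbitrarily small total volume for which the unforced, three-dimensional Boussinesq equations have a steady solution with $\Nu\gtrsim(\Ra/\log\log\Ra)^{1/2}$. The double logarithm is absent if $\Pra\gtrsim\log\log\Ra$, and the bound is then sharp up to a constant. Thus branching flows, whose optimality was known only for externally driven fluids, can be powered by the heat they carry. The main tool is a realization principle: a given flow is a limit of exact solutions past obstacles whenever the force left over in its momentum equation points nearly along it.
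\end{abstract}

\maketitle

\section{Introduction}

Take a layer of fluid, heat its floor and cool its ceiling. We may not stir it, but we may fix in place as many solid obstacles as we like. How should they be arranged so that buoyancy carries the most heat, and how much is that? Obstacles supply no energy and each one adds friction, so it is not obvious that they help. Experiments and simulations show that they can \cite{bao,liu}, and their placement is a subject of numerical design \cite{alexandersen}.

The question also bears on the search for sharp bounds on convection. The Nusselt number $\Nu$, which measures heat transfer, is at most a constant times $\Ra^{1/2}$, where $\Ra$ is the Rayleigh number. This was shown by Howard \cite{howard}, refined by Busse \cite{busse}, and proved without statistical hypotheses by Doering and Constantin \cite{dc}. The exponent $1/2$ is that of the ``ultimate regime'' predicted by Kraichnan \cite{kraichnan} and Spiegel \cite{spiegel}. For no-slip plates and a fixed finite Prandtl number it has been neither lowered nor shown to occur. Computed steady rolls suggest the exponent $1/3$ \cite{wgd}, which is an upper bound at infinite Prandtl number \cite{cm}. Simulations with rough plates come close to $1/2$ \cite{tsw}, but the corresponding bound degenerates as the plates steepen \cite{gd}. Proven lower bounds are scarce; a recent one uses random forcing and has the exponent $7/192$ \cite{fp}. Saturation of a bound has been demonstrated in a different problem, with balanced internal sources and sinks, by an asymptotic construction \cite{miquel}.

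Much more is known once the momentum equation is dropped. Hassanzadeh, Chini and Doering \cite{hcd} proposed maximizing $\Nu$ over all incompressible flows with a given mean enstrophy $\Pe^2$. Howard's bound then reads $\Nu\lesssim\Pe^{2/3}$. Tobasco and Doering \cite{td,dt} reached it up to a logarithm using branching flows, and Tobasco \cite{tobasco} did the same for an internally heated disc. In three dimensions the logarithm disappears, as computed by Motoki, Kawahara and Shimizu \cite{mks} and proved by Kumar \cite{kumar}. All these flows are driven by a body force, read off from the Navier--Stokes equations after the flow is chosen. Their limitation is that most of their energy is dissipated next to the plates, whereas buoyancy does its work throughout the layer. Nothing in these designs lets buoyancy deliver that energy. We show that obstacles can.

To state the problem, let $\Omega=(\R/\mathbb{Z})^2\times(0,1)$ with coordinates $(x,y,z)$, and let $\cO\subset\Omega$ be a finite union of disjoint, closed, smooth solid bodies. In non-dimensional variables, the velocity $\bu$ and temperature $T$ obey
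\begin{equation}\label{eq:boussinesq}
\begin{cases}
\Pra^{-1}(\partial_t\bu+\bu\cdot\nabla\bu)+\nabla p=\Delta\bu+\Ra\,T\be_z,\quad\nabla\cdot\bu=0 & \text{in }\Omega\setminus\cO\\
\bu=\mathbf{0} & \text{on }\cO\cup\partial\Omega\\
\partial_tT+\bu\cdot\nabla T=\Delta T & \text{in }\Omega\\
T=\tfrac12\text{ at }z=0,\quad T=-\tfrac12\text{ at }z=1.
\end{cases}
\end{equation}
The Prandtl number $\Pra$ lies in $(0,\infty]$. The obstacles have the same thermal properties as the fluid, so they cannot act as fins; all they do is hold it still. For $\cO=\emptyset$ this is Rayleigh--B\'enard convection. With $w=\bu\cdot\be_z$, the Nusselt number is
\[
\Nu=1+\limsup_{\tau\to\infty}\frac1\tau\int_0^\tau\!\int_\Omega wT\,d\bx\,dt.
\]
Let $\Nu_{\max}(\Ra,\Pra)$ be the supremum of $\Nu$ over all $\cO$ and all weak solutions that satisfy the energy inequality and have $|T|\le\frac12$.

\begin{thm}\label{thm:main}
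There is a numerical constant $c>0$ such that
\[
c\,\min\left\{1,\sqrt{\frac{\Pra}{\log\log\Ra}}\right\}\Ra^{1/2}\le\Nu_{\max}(\Ra,\Pra)\le\Ra^{1/2}
\]
for all $\Ra\ge16$ and $\Pra\in(0,\infty]$. The lower bound is achieved by steady solutions of \eqref{eq:boussinesq}, with obstacles that are spheroids of arbitrarily small total volume.
\end{thm}

\begin{rem}
At every fixed $\Pra$ the optimal exponent is therefore $1/2$. For large $\Ra$, our solutions carry more heat than Kraichnan's logarithmically corrected law $\Ra^{1/2}(\log\Ra)^{-3/2}$ predicts. If $\Pra\gtrsim\log\log\Ra$, then $\Nu_{\max}\sim\Ra^{1/2}$. The energy balance $\Pe^2=\Ra(\Nu-1)$ shows that the solutions then have $\Nu\sim\Pe^{2/3}$, so no pump dissipating the same power can beat them by more than a constant. For $\Pra=\infty$, we see that the $\Ra^{1/3}$ bound of \cite{cm} fails after removing from the layer a set of arbitrarily small volume.
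\end{rem}

\begin{rem}
The theorem does not decide whether the empty layer has an ultimate regime. It does show that any proof of a smaller exponent must use the absence of obstacles, which the arguments of \cite{howard,busse,dc} do not. Our arrays depend on $\Ra$ and $\Pra$, and we make no claim about stability.
\end{rem}

The proof has two independent parts. The first replaces the momentum equation with an inequality. A cloud of tiny bodies exerts a drag $-\sigma\bu$ on the fluid, where the matrix $\sigma(\bx)$ depends on their density and orientation. This is Brinkman's law, derived rigorously by Allaire \cite{allaire}; treating the drag as a design variable goes back to Borrvall and Petersson \cite{bp}. We use it in reverse, choosing the flow and pressure first and letting $\sigma$ absorb whatever force remains. This is possible if that force points nearly along the flow. The Reynolds number is large and the linearized equations may be singular, so convergence of the drag law does not by itself produce a solution. We get one by adjusting finitely many parameters of the cloud as part of a fixed point argument.

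The second part is a flow that passes this test. Picture thin vertical sheets, alternately rising and sinking, with a mean volume flux $U$ and spacing $d$. If the rising fluid is hotter by an amount of order one, buoyancy supplies a pressure head $\sim\Ra$ around each circuit. To pick up heat at the rate $\Nu\sim U$, the sheets must refine to a spacing $\delta\sim1/U$ at the plates. The head pays for friction in that boundary layer, for friction in the bulk, and for accelerating the fluid in each of $n$ stages of refinement:
\[
\Ra\sim\frac U\delta+\frac U{d^2}+\frac{nU^2}{\Pra}.
\]
We take $d\sim U^{-1/2}$. One stage can change the spacing from $\ell$ to $\delta(\ell/\delta)^{3/2}$ with little friction, so $n\sim\log\log U$. Solving for $U$ gives the theorem. Successive families of sheets are set at right angles, as in a manifold microchannel heat sink \cite{he}. As in Kumar's pipes \cite{kumar}, the third dimension lets the hot and cold streams branch without meeting.

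The factor $n$ appears because we make no attempt to recover the kinetic energy spent in each stage. We conjecture that it can be removed, so that $\Nu_{\max}\sim_{\Pra}\Ra^{1/2}$ for every $\Pra$.

We start in Section \ref{sec:bounds} with the upper bound. Section \ref{sec:realize} proves the realization principle. Section \ref{sec:branching} constructs the branching flows, estimates their heat transfer and pressure head, and ends with the proof of the lower bound.

\subsection{Notation}

We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if also $B\lesssim A$. Each section says what $C$ may depend on. An overline denotes the average over $x$ and $y$. Integrals and norms are over $\Omega$ unless marked otherwise; note $|\Omega|=1$. We let $V$ be the space of divergence-free fields in $H^1_0(\Omega;\R^3)$, and $X$ its closure in $L^5$. The embedding $V\subset X$ is compact.

\section{A priori bounds on heat transfer}\label{sec:bounds}

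The upper bound is classical, and the only point is that it does not see the obstacles. We give the short argument of Seis \cite{seis}.

\begin{proof}[Proof of the upper bound from Theorem \ref{thm:main}]
The obstacles do no work, so the energy inequality bounds the long-time average of $\|\nabla\bu\|_2^2$ by $\Ra\,\Nu$. By the heat equation, the average of $\overline{wT-\partial_zT}$ over $t\in(0,\tau)$ is independent of $z$ up to an error $O(1/\tau)$. Average it over $z\in(0,\delta)$, and use $|T|\le\frac12$ and $\overline{|w|}\le z^{1/2}\|\nabla\bu\|_2$. Letting $\tau\to\infty$, we find
\[
\Nu\le\frac1\delta+\frac13\sqrt{\delta\,\Ra\,\Nu}\qquad\forall\,\delta\in(0,1].
\]
If $\Nu\ge2$, the choice $\delta=2/\Nu$ gives $\Nu\le\frac{2\sqrt2}3\Ra^{1/2}$. Otherwise there is nothing to prove.
\end{proof}

From here on, everything is steady. Given $\bu\in X$, let $T[\bu]$ be the weak solution of $\bu\cdot\nabla T=\Delta T$ with the boundary values in \eqref{eq:boussinesq}. The advective part of the corresponding bilinear form on $H_0^1$ is antisymmetric, and is bounded by a constant times $\|\bu\|_3$. Hence $T[\bu]$ exists, is unique, and defines a $C^1$ map from $X$ to $H^1(\Omega)$. It satisfies $|T|\le\frac12$, and integration by parts gives
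\begin{equation}\label{eq:flux}
\Nu=\int|\nabla T|^2=\overline{wT-\partial_zT}\,(z)\qquad\text{for a.e. }z.
\end{equation}

\section{Realizing flows with obstacles}\label{sec:realize}

This section proves the following criterion. The parameters $\Ra$ and $\Pra$ are fixed, and implicit constants may depend on them and on the given flow.

\begin{prop}\label{prop:realize}
There is a numerical constant $\alpha\in(0,1)$ with the following property. Let $\bu_0$ be smooth, divergence-free and compactly supported in $\Omega$, let $p_0$ be Lipschitz on $\Omega$, and define
\begin{equation}\label{eq:residual}
\bF=\Ra\,T[\bu_0]\be_z-\nabla p_0+\Delta\bu_0-\Pra^{-1}\bu_0\cdot\nabla\bu_0.
\end{equation}
Suppose that, a.e.\ on $D=\{\bu_0\ne\mathbf0\}$, $|\bF|$ is bounded below by a positive constant and the angle between $\bF$ and $\bu_0$ is at most $\alpha$. Then, for every $\varepsilon_0>0$, there are a finite union $\cO$ of disjoint spheroids and a steady solution $(\bu,T)$ of \eqref{eq:boussinesq} such that
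\[
|\cO|+\|\bu-\bu_0\|_5+\|T-T[\bu_0]\|_{H^1}<\varepsilon_0.
\]
\end{prop}

\begin{rem}
Nothing is asked of $\bF$ outside $D$. There the cloud will be dense enough to act as a wall.
\end{rem}

We regard $f=(\mathbf h,H)\in Y=L^2\times L^{5/2}$ as the force $(f,\bv)=\int\mathbf h\cdot\bv+H:\nabla\bv$. Let $S_\cO f$ be the Stokes flow it drives past $\cO$. That is, $S_\cO f\in V$ vanishes on $\cO$, and $\int\nabla S_\cO f:\nabla\bv=(f,\bv)$ for all $\bv\in V$ vanishing on $\cO$. The map
\[
\cF(\bu)=\left(\Ra\,T[\bu]\be_z,\ \Pra^{-1}\bu\otimes\bu\right)
\]
is $C^1$ from $X$ to $Y$ and is bounded on bounded sets. Steady weak solutions of \eqref{eq:boussinesq} are the fixed points of $S_\cO\cF$. By elliptic regularity, they are smooth in the fluid.

Similarly, given a bounded field $\sigma(\bx)$ of non-negative symmetric matrices, let $S_\sigma f\in V$ solve
\begin{equation}\label{eq:brinkman}
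\int\nabla S_\sigma f:\nabla\bv+\sigma S_\sigma f\cdot\bv=(f,\bv)\qquad\forall\,\bv\in V.
\end{equation}

\subsection{Clouds of spheroids}

Fix a prolate spheroid $E$ centered at the origin. For $\bb\in\R^3$, let $(\bW,P)$ be the decaying Stokes flow outside $E$ with $\bW=\bb$ on $E$. We use two classical facts. First, $|\nabla^k\bW|\lesssim|\bb||\bx|^{-1-k}$ and $|\nabla^kP|\lesssim|\bb||\bx|^{-2-k}$ for large $|\bx|$ \cite[Chapter V]{galdi}. Second, the force on the fluid is $M\bb$, where
\[
M=m_\perp I+(m_\parallel-m_\perp)\,\mathbf n\otimes\mathbf n,\qquad0<m_\parallel<m_\perp,
\]
and $\mathbf n$ is the axis of $E$ \cite[Chapter 5]{hb}.

Let $E_1,\dots,E_6$ be copies of $E$ aligned with the six axes through opposite vertices of a regular icosahedron. The matrices $\mathbf n_i\otimes\mathbf n_i$ sum to $2I$. Their Gram matrix has $1$ on the diagonal and $1/5$ off it, so they are a basis of the symmetric matrices. The map $B\mapsto m_\perp(\operatorname{tr}B)I+(m_\parallel-m_\perp)B$ is invertible. Hence the drag matrices $M_1,\dots,M_6$ are a basis too, and $I=c_*\sum M_i$ for some $c_*>0$.

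For a unit vector $\mathbf e$ and a vector $\bb$, define the symmetric matrix
\[
\mathcal T(\mathbf e,\bb)=\bb\otimes\mathbf e+\mathbf e\otimes\bb-(\bb\cdot\mathbf e)\,\mathbf e\otimes\mathbf e,\qquad\text{so that}\qquad\mathcal T(\mathbf e,\bb)\mathbf e=\bb.
\]
We fix $\alpha$ so small that, whenever the angle between unit vectors $\mathbf e$ and $\mathbf e'$ is at most $\alpha$, the coordinates of $I+\mathcal T(\mathbf e,\mathbf e'-\mathbf e)$ in the basis $\{M_i\}$ lie in $[c_*/2,2c_*]$.

Now let $\sigma=\sum c_i(\bx)M_i$, where the $c_i$ are measurable and lie between two positive constants. Tile $\Omega$ by cubes $Q$ of side $\varepsilon$, with $1/\varepsilon\in\mathbb N$. In each cube choose six disjoint balls $B_{Q,i}$ of radius $\varepsilon/20$, with centers $\bx_{Q,i}$. Define
\[
\cO_\varepsilon(\sigma)=\bigcup_{Q,i}\left(\bx_{Q,i}+r_{Q,i}E_i\right),\qquad r_{Q,i}=\int_Qc_i\,d\bx\sim\varepsilon^3.
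\]
Its volume is $O(\varepsilon^6)$. The next lemma is a version of Allaire's theorem \cite{allaire}; see \cite{hms} for clouds with general shapes and orientations. We need weakly converging forces, so we include a proof. It uses the oscillating test functions of Cioranescu and Murat \cite{cmu}.

\begin{lem}\label{lem:cloud}
Let $\sigma$ be as above. If $\sigma_\varepsilon\to\sigma$ uniformly and $f_\varepsilon\rightharpoonup f$ in $Y$ along a sequence $\varepsilon\to0$, then $S_{\cO_\varepsilon(\sigma_\varepsilon)}f_\varepsilon\to S_\sigma f$ in $X$.
\end{lem}

\begin{proof}
Call the flows $\bv_\varepsilon$. They are bounded in $V$, so along a subsequence they converge to some $\bv$, weakly in $V$ and strongly in $X$. It suffices to verify \eqref{eq:brinkman} for $\bv$ and a smooth, compactly supported, divergence-free test field $\bphi$.

Write $j=(Q,i)$. Let $(\bW_j,P_j)$ be the exterior Stokes flow that equals $\bphi(\bx_j)$ on the $j$th obstacle. Let $\chi_j\in C_c^\infty(B_j)$ be a cutoff function, equal to one on the concentric ball of half the radius. On the annulus between these balls,
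\[
|\nabla^k\bW_j|\lesssim\varepsilon^{2-k}\quad\text{and}\quad|\nabla^kP_j|\lesssim\varepsilon^{1-k}.
\]
The function $\nabla\chi_j\cdot\bW_j$ has mean zero. Bogovskii's operator \cite[Section III.3]{galdi} gives a field $\mathbf z_j$ in $H_0^2$ of the annulus with this divergence and with $\|\nabla^2\mathbf z_j\|_2\lesssim\varepsilon^{3/2}$. Set $\bpsi_j=\chi_j\bW_j-\mathbf z_j$. Then
\[
\int|\nabla\bpsi_j|^{5/3}\lesssim r_j^{4/3}+\varepsilon^{14/3}\lesssim\varepsilon^4,
\]
so $\sum\bpsi_j\to\mathbf0$ in $W^{1,5/3}$.

Next, cut off a vector potential for $\bphi-\bphi(\bx_j)$ at the scale $r_j$, and take its curl. This gives a divergence-free field $\tilde\bpsi_j$ that equals $\bphi-\bphi(\bx_j)$ on the obstacle, is supported within a distance $O(r_j)$ of it, and has a bounded gradient. Thus $\sum\tilde\bpsi_j\to\mathbf0$ in $H^1$. The field
\[
\bphi_\varepsilon=\bphi-\sum_j(\bpsi_j+\tilde\bpsi_j)
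\]
belongs to $V$ and vanishes on the obstacles. It converges to $\bphi$ in $W^{1,5/3}$, and hence in $L^2$. Therefore $(f_\varepsilon,\bphi_\varepsilon)\to(f,\bphi)$.

Outside the obstacle, $\bG_j=-\Delta\bpsi_j+\nabla(\chi_jP_j)$ is supported in the annulus and has $\|\bG_j\|_2\lesssim\varepsilon^{3/2}$. The momentum flux of $(\bW_j,P_j)$ through the inner sphere is the drag, so the divergence theorem gives $\int\bG_j=-r_jM_i\bphi(\bx_j)$. It follows that $\sum\bG_j$ is bounded in $L^2$ and converges weakly to $-\sigma\bphi$. Since $\bv_\varepsilon$ is divergence-free and vanishes on the obstacles, $\int\nabla\bv_\varepsilon:\nabla\bpsi_j=\int\bv_\varepsilon\cdot\bG_j$. Consequently,
\[
(f_\varepsilon,\bphi_\varepsilon)=\int\nabla\bv_\varepsilon:\nabla\bphi-\int\bv_\varepsilon\cdot\sum_j\bG_j+o(1)\to\int\nabla\bv:\nabla\bphi+\sigma\bv\cdot\bphi.\qedhere
\]
\end{proof}

\subsection{From designs to exact solutions}

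\begin{proof}[Proof of Proposition \ref{prop:realize}]
\emph{Step 1: choosing the drag.} On $D$, let
\[
\mathbf e=\frac{\bu_0}{|\bu_0|},\qquad\mu=\frac{|\bF|}{|\bu_0|},\qquad\Sigma=I+\mathcal T\left(\mathbf e,\frac{\bF}{|\bF|}-\mathbf e\right).
\]
Off $D$, let $\mu=\infty$ and $\Sigma=I$. Then $\mu$ is bounded below by a positive constant, and $\sigma_0=\mu\Sigma$ satisfies $\sigma_0\bu_0=\bF$ on $D$. Define $S_{\sigma_0}$ by \eqref{eq:brinkman}, with the drag integrated over $D$ and with $V$ replaced by the Hilbert space
\[
V_0=\left\{\bv\in V:\bv=\mathbf0\text{ a.e. off }D,\ \int_D\mu|\bv|^2<\infty\right\}.
\]
As $\bF$ is bounded, $\bu_0\in V_0$. Testing \eqref{eq:residual} against $\bv\in V_0$ eliminates $p_0$, and shows that
\[
\bu_0=S_{\sigma_0}\cF(\bu_0).
\]

\emph{Step 2: controlling the linearization.} Let $\mathcal K=S_{\sigma_0}\cF'(\bu_0)$. This is a compact operator on $X$ with range in $V_0$, so the range of $I-\mathcal K$ is closed and has finite codimension. Every $\bv\in X$ equals $(I-\mathcal K)\bv+\mathcal K\bv$, so this range and $V_0$ together span $X$. Also, the fields $S_{\sigma_0}(\bg,0)$ with $\bg\in C_c^\infty(D;\R^3)$ are dense in $V_0$. Indeed, an element of $V_0$ orthogonal to all of them vanishes a.e.\ on $D$, and so is zero. We can therefore choose $\bg_1,\dots,\bg_L\in C_c^\infty(D;\R^3)$ such that the fields $S_{\sigma_0}(\bg_l,0)$ span a complement of the range of $I-\mathcal K$.

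For $a\in\R^L$, define
\[
\sigma_a=\mu\Sigma+\sum_{l=1}^La_l\frac{\mathcal T(\mathbf e,\bg_l)}{|\bu_0|}\qquad\text{and}\qquad\Psi(\bu,a)=\bu-S_{\sigma_a}\cF(\bu).
\]
The matrices in the sum are bounded, and the $l$th one maps $\bu_0$ to $\bg_l$. So $\Psi$ is $C^1$ near its zero $(\bu_0,0)$, with
\[
\Psi'(\bu_0,0)(\bv,a)=(I-\mathcal K)\bv+\sum_la_lS_{\sigma_0}(\bg_l,0).
\]
This derivative is onto and has a finite-dimensional kernel, so it has a bounded right inverse $(R_1,R_2):X\to X\times\R^L$. The last display shows that $I-R_1$ is compact. Moreover,
\begin{equation}\label{eq:expansion}
\Psi(\bu_0+R_1\bv,R_2\bv)=\bv+o(\|\bv\|_5)\qquad\text{as }\bv\to\mathbf0.
\end{equation}

\emph{Step 3: approximating the drag.} Define $\sigma_a^k$ like $\sigma_a$, but with $\min\{\mu,k\}$ in place of $\mu$, where $k\in\mathbb N$. There is an $a_0>0$ such that, for $|a|\le a_0$, the coordinates of $\sigma_a^k$ in the basis $\{M_i\}$ are comparable to $\min\{\mu,k\}$.

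Suppose that $a_k\to a$ and $f_k\rightharpoonup f$, and let $\bv_k=S_{\sigma^k_{a_k}}f_k$. Both $\nabla\bv_k$ and $\min\{\mu,k\}^{1/2}\bv_k$ are bounded in $L^2$. Hence any weak limit $\bv$ belongs to $V_0$, and the second sequence converges weakly to $\mu^{1/2}\bv$ in $L^2(D)$. For a test field $\bphi\in V_0$, the product $\min\{\mu,k\}^{1/2}\bphi$ converges strongly. Passing to the limit gives $\bv=S_{\sigma_a}f$, and the convergence is strong in $X$. Likewise, $S_{\sigma_{a_k}}f_k\to S_{\sigma_a}f$ in $X$. Since bounded sets of $Y$ are weakly sequentially compact, we conclude that
\[
\sup_{|a|\le a_0}\|S_{\sigma_a^k}-S_{\sigma_a}\|_{Y\to X}\to0\qquad\text{as }k\to\infty.
\]
For fixed $k$, Lemma \ref{lem:cloud} and the same reasoning show that
\[
\sup_{|a|\le a_0}\|S_{\cO_\varepsilon(\sigma_a^k)}-S_{\sigma_a^k}\|_{Y\to X}\to0\qquad\text{as }\varepsilon\to0.
\]
Taking first $k$ large and then $\varepsilon$ small, we obtain arrays $\cO(a)=\cO_\varepsilon(\sigma_a^k)$ of arbitrarily small volume, for which $S_{\cO(a)}$ is as close as we like to $S_{\sigma_a}$, uniformly in $a$.

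Changing $a$ only dilates each of finitely many spheroids, and does so continuously. Divergence-free fields vanishing near $\cO(a)$ are dense among those vanishing on it, and they remain admissible test fields for nearby $a$. Hence $(a,f)\mapsto S_{\cO(a)}f$ is continuous with values in $X$.

\emph{Step 4: a fixed point.} Choose $r>0$ so small that, on the ball $\|\bv\|_5\le r$, we have $|R_2\bv|\le a_0$ and the remainder in \eqref{eq:expansion} is at most $r/2$. By Step 3, we can choose the arrays so that
\[
\tilde\Psi(\bu,a)=\bu-S_{\cO(a)}\cF(\bu)
\]
is within $r/2$ of $\Psi$ at all the corresponding points $(\bu_0+R_1\bv,R_2\bv)$. Then
\[
\bv\mapsto\bv-\tilde\Psi(\bu_0+R_1\bv,R_2\bv)=(I-R_1)\bv-\bu_0+S_{\cO(R_2\bv)}\cF(\bu_0+R_1\bv)
\]
is a continuous, compact map of the ball into itself. By Schauder's theorem it has a fixed point $\bv$. The velocity $\bu=\bu_0+R_1\bv$ solves \eqref{eq:boussinesq} with $\cO=\cO(R_2\bv)$. As $r$ is arbitrarily small and $T[\,\cdot\,]$ is continuous, the proof is complete.
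\end{proof}

\section{Branching flows driven by buoyancy}\label{sec:branching}

We now build a flow satisfying the hypotheses of Proposition \ref{prop:realize}. The construction uses a small number $s_0$, a large number $K$, a small power of two $\theta$, and a large integer $m$, chosen in that order. Implicit constants may depend on $s_0$ and $K$, but not on $\theta$, $m$, $\Ra$ or $\Pra$.

\subsection{Branching flows}

Set
\[
d=2^{-m},\qquad U=\frac\theta{d^2},\qquad\delta=\frac1U.
\]
Choose integers $0=k_0<k_1<\dots<k_n$ by starting from $k_n=\log_2(d/\delta)$ and putting $k_j=\lfloor2k_{j+1}/3\rfloor$ until zero is reached. Define the scales and heights
\[
\ell_j=2^{k_j}\delta,\qquad z_0=\delta,\qquad z_{j+1}=z_j+K\ell_{j+1}.
\]
Thus $\ell_0=\delta$ and $\ell_n=d$. Since $k_{j+1}-2k_j\le(3-k_j)/2$ and the $k_j$ are distinct,
\begin{equation}\label{eq:scales}
\sum_{j=0}^{n-1}\frac{\ell_{j+1}}{\ell_j^2}\lesssim U,\qquad n\lesssim\log\log U,\qquad z_n\lesssim d,\qquad\frac{\ell_{n-1}}d\to0\quad\text{as }m\to\infty.
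\end{equation}

Fix a smooth, even function $\rho\ge0$, supported in $[-1,1]$, with $\sum_{k\in\mathbb Z}\rho(t-k)=1$. For $s\in[s_0,1]$, let
\[
A(t,s)=\sum_{k\in\mathbb Z}\frac1s\,\rho\left(\frac{t-k}s\right),\qquad J(t,s)=\sum_{k\in\mathbb Z}\frac{t-k}{s^2}\,\rho\left(\frac{t-k}s\right).
\]
These functions are $1$-periodic in $t$, and
\begin{equation}\label{eq:AJ}
\partial_sA+\partial_tJ=0,\qquad|J|\le A,\qquad\int_0^1A\,dt=1,\qquad A(t,1)=1.
\end{equation}
The last identity is what allows the period to change. By \emph{sheets of period $\ell$} in a horizontal coordinate $\eta$, we mean the vertical flow
\[
U\left[A\left(\frac\eta\ell-\frac14,s_0\right)-A\left(\frac\eta\ell+\frac14,s_0\right)\right]\be_z.
\]
The rising and sinking sheets have thickness at most $2s_0\ell$, and the fluid between them is at rest. We define the flow $\bu$ for $z\le\frac12$ in three parts.

\emph{The boundary layer $0<z<\delta$.} Let $\eta$ be a horizontal coordinate. In the plane of $(\eta/\delta,z/\delta)$, fix a smooth, embedded, U-shaped curve in $[-\frac14,\frac14]\times[\frac14,\infty)$. It descends along the left edge and rises along the right, and is vertical above the height $\frac34$. Fix $s_0\le2^{-13}$ so small that arclength and the signed distance $\nu$ are smooth coordinates for $|\nu|\le2s_0$, with a Jacobian between $\frac12$ and $2$. With $\mathbf t$ the unit tangent, let
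\[
\bu=\frac U{s_0}\,\rho\left(\frac\nu{s_0}\right)\mathbf t,
\]
and repeat this with period $\delta$ in $\eta$. The flow is divergence-free, since it has a streamfunction depending only on $\nu$. Near $z=\delta$ it consists of sheets of period $\ell_0$.

\emph{The stages $z_j<z<z_{j+1}$, for $j=0,\dots,n-1$.} The flow arrives at $z_j$ as sheets of period $\ell_j$ in one horizontal coordinate, which we again call $\eta$. Let $\xi$ be the other. Fix a smooth function $\hat s:[0,1]\to[s_0,1]$, equal to $1$ near $0$ and to $s_0$ on $[\frac13,1]$. Define
\[
s_1(z)=\hat s\left(\frac{z-z_j}{K\ell_{j+1}}\right),\quad s_2(z)=\hat s\left(\frac{z_{j+1}-z}{K\ell_{j+1}}\right),\quad A_1^\pm=A\left(\frac\xi{\ell_{j+1}}\mp\frac14,s_1\right),\quad A_2^\pm=A\left(\frac\eta{\ell_j}\mp\frac14,s_2\right),
\]
and define $J_1^\pm$ and $J_2^\pm$ in the same way. Let $\bu=\bu^+-\bu^-$, where
\[
\bu^\pm=U\left(\ell_{j+1}s_1'J_1^\pm A_2^\pm\,\be_\xi+\ell_js_2'A_1^\pm J_2^\pm\,\be_\eta+A_1^\pm A_2^\pm\,\be_z\right).
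\]
Each of these fields is divergence-free by \eqref{eq:AJ}. In words, the sheets first contract into columns, and the columns then spread sideways until they join up. The flow leaves at $z_{j+1}$ as sheets of period $\ell_{j+1}$ in $\xi$. At every height one of $s_1$ and $s_2$ equals $s_0$, so $\bu^+$ and $\bu^-$ have disjoint supports.

\emph{The bulk $z_n<z\le\frac12$.} Here the flow consists of sheets of period $d$. We label the horizontal coordinates so that these sheets vary in $y$.

Extend $\bu$ to $z>\frac12$ so that $w$ is even and the horizontal components are odd about $z=\frac12$. The result is smooth, divergence-free and compactly supported in $\Omega$. It has the period $d$ in $y$ and $\ell_{n-1}$ in $x$, and by uniqueness so does $T=T[\bu]$.

For $\delta\le z\le1-\delta$, the rising and sinking parts each carry the mean flux $U$. As $|J|\le A$, their horizontal speed is at most a numerical constant times $|w|/K$. We fix $K\ge1$ so that $\bu$ is within the angle $\alpha/2$ of $\pm\be_z$ wherever $\pm w>0$ in this range of heights.

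Finally, we record the forces. Differentiating the formulas gives
\begin{equation}\label{eq:forces}
|\Delta\bu|+\frac{|\bu\cdot\nabla\bu|}{\Pra}\le g(z),\qquad g=C\times\begin{cases}U\delta^{-2}+\Pra^{-1}U^2\delta^{-1}&\text{in the boundary layers}\\ U\ell_j^{-2}+\Pra^{-1}U^2\ell_{j+1}^{-1}&\text{in stage }j\\ Ud^{-2}&\text{in the bulk.}\end{cases}
\end{equation}
In particular, $\bu\cdot\nabla\bu$ does not contain the factor $1/\ell_j$, because the velocity in the $\eta$-direction is $O(U\ell_j/\ell_{j+1})$. By \eqref{eq:scales},
\begin{equation}\label{eq:loss}
\int_0^1g\,dz\lesssim U^2\left(\frac1\theta+\frac n{\Pra}\right).
\end{equation}

\subsection{Lower bounds on branching flows}

We need two estimates on $T$. In both, $\Nu$ denotes the quantity \eqref{eq:flux} for our flow.

\subsubsection{The heat flux}

As in the variational bounds of \cite{dt,kumar,tobasco}, we use a test function that is constant along streamlines except near the plates.

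\begin{lem}\label{lem:flux}
If $\theta$ is small enough, then for all large $m$,
\[
\Nu\ge\frac{U^2d^2}{64}=\frac{\theta U}{64}.
\]
\end{lem}

\begin{proof}
Let $\Phi$ be the $1$-periodic function that equals $\pm1$ for $|t\mp\frac14|\le\frac18$ and is linear in between, so that $|\Phi'|\le8$. Define a Lipschitz function $\varphi$, even about $z=\frac12$, by
\[
\varphi=\begin{cases}(z/\delta)\,\Phi(\eta/\delta)&\text{in the lower boundary layer}\\ (1-\kappa(z))\,\Phi(\eta/\ell_j)+\kappa(z)\,\Phi(\xi/\ell_{j+1})&\text{in stage }j\\ \Phi(y/d)&\text{in the bulk.}\end{cases}
\]
Here $\kappa$ is zero in the first third of the stage, one in the last third, and linear in the middle third, where $s_1=s_2=s_0$. For $\delta\le z\le1-\delta$, we have $\varphi=\pm1$ wherever $\pm w>0$. Hence $\bu\cdot\nabla\varphi=0$ there. Since $|\nabla\varphi|\lesssim1/\ell_j$ in stage $j$, \eqref{eq:scales} gives
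\[
\|\nabla\varphi\|_2\le C\sqrt U+\frac8d.
\]

As $\varphi$ vanishes at the plates, the heat equation yields
\[
\int T\,\bu\cdot\nabla\varphi=\int\nabla T\cdot\nabla\varphi\le\sqrt{\Nu}\,\|\nabla\varphi\|_2.
\]
By the divergence theorem, the integral of $\bu\cdot\nabla\varphi$ is $2U$ over the lower boundary layer and $-2U$ over the upper one. Replacing $T$ in each layer by its value at the plate therefore turns the left side into $2U$. The error in doing so is at most
\[
C\,\frac U\delta\,\delta^{3/2}\|\nabla T\|_2=C\sqrt{U\,\Nu}
\]
by Poincar\'e's inequality. Altogether, $2U\le(C\sqrt U+8/d)\sqrt{\Nu}$. Now $\sqrt U=\sqrt\theta/d$, and we fix $\theta$ so that $C\sqrt\theta\le8$.
\end{proof}

\subsubsection{The pressure head}

Proposition \ref{prop:realize} has a pointwise hypothesis, so we must compare the coldest rising fluid with the hottest sinking fluid. For $\delta\le z\le1-\delta$, define
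\[
T^+(z)=\inf_{\{w(\cdot,z)>0\}}T(\cdot,z)\qquad\text{and}\qquad T^-(z)=\sup_{\{w(\cdot,z)<0\}}T(\cdot,z).
\]

\begin{lem}\label{lem:head}
For all large $m$,
\[
\int_\delta^{1-\delta}(T^+-T^-)\,dz\ge\frac\theta{256}.
\]
\end{lem}

\begin{proof}
Since $|T|\le\frac12$ and $z_n\to0$, it suffices to estimate the integral over the bulk $\mathcal I=(z_n,1-z_n)$. There $\bu=w(y)\be_z$.

First we show that $T$ hardly depends on $x$. Write $\ell=\ell_{n-1}$. For any $x_0$, the function $T(x_0+x,y,z)-T(x_0-x,y,z)$ solves the heat equation in the bulk. It is bounded by one and vanishes at $x=0$ and $x=\ell/2$. On the slab between these planes, compare it with
\[
b=\sqrt2\cos\left(\frac{\pi x}\ell-\frac\pi4\right)\left(e^{-(z-z_n)/\lambda}+e^{-(1-z_n-z)/\lambda}\right),\qquad\lambda=\ell+\|w\|_\infty\ell^2.
\]
This function is positive, is at least one at the ends of $\mathcal I$, and satisfies
\[
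\bu\cdot\nabla b-\Delta b\ge\left(\frac{\pi^2}{\ell^2}-\frac{\|w\|_\infty}\lambda-\frac1{\lambda^2}\right)b\ge0.
\]
By the maximum principle, the difference is bounded in absolute value by $b$. Let $\tilde T(y,z)$ be the average of $T$ in $x$, and let $e(z)=\sup_{x,y}|T-\tilde T|$. As $x_0$ was arbitrary,
\[
\int_{\mathcal I}e\,dz\lesssim\lambda\lesssim\ell+\theta\left(\frac\ell d\right)^2\to0\qquad\text{as }m\to\infty.
\]

Next, $\tilde T$ is $d$-periodic in $y$. By the Cauchy--Schwarz inequality, its oscillation across one sheet at the height $z$ is at most $\sqrt{2s_0}\,d\,(\overline{|\nabla T|^2})^{1/2}$. The quantity $\overline{wT}/U$ is a weighted mean of $\tilde T$ over a rising sheet, minus one over a sinking sheet. Hence
\[
T^+-T^-\ge\frac{\overline{wT}}U-2\sqrt{2s_0}\,d\left(\overline{|\nabla T|^2}\right)^{1/2}-2e\qquad\text{on }\mathcal I.
\]
By \eqref{eq:flux}, $\int_{\mathcal I}\overline{wT}\,dz\ge|\mathcal I|\,\Nu-1$. By Lemma \ref{lem:flux}, $d\sqrt{\Nu}\le8\,\Nu/U$. Therefore
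\[
\int_{\mathcal I}(T^+-T^-)\,dz\ge\left(|\mathcal I|-16\sqrt{2s_0}\right)\frac{\Nu}U-o(1).
\]
Our choice of $s_0$ makes $16\sqrt{2s_0}\le\frac14$, and $|\mathcal I|\ge\frac34$ for large $m$. So the right side is at least $\theta/128-o(1)$.
\end{proof}

\subsection{Optimal branching flows}

All that is left is to distribute the available head along the flow, and to take $U$ as large as it permits. The constants $s_0$, $K$ and $\theta$ are now fixed, and implicit constants may depend on all three.

\begin{proof}[Proof of the lower bound from Theorem \ref{thm:main}]
Let $\beta=1/\sin(\alpha/2)>2$. For $\delta\le z\le1-\delta$, define Lipschitz functions $p^\pm(z)$ by
\[
\frac{dp^\pm}{dz}=\Ra\,T^\pm\mp\beta g.
\]
Put
\[
P_0=\frac12\int_\delta^{1-\delta}\left[\Ra\,(T^+-T^-)-2\beta g\right]dz,
\]
and choose the constants of integration so that $p^--p^+=P_0$ at $z=\delta$. Then $p^+-p^-=P_0$ at $z=1-\delta$.

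We define $p_0$ on the support of $\bu$. Between the boundary layers, let it be $p^+$ on the rising part and $p^-$ on the sinking part. In each U-turn, let it be the affine function of arclength that matches these values at both ends. It then falls by $P_0$ in the direction of the flow. The resulting function is locally Lipschitz on a compact set, so it extends to a Lipschitz function on $\Omega$.

We check the hypotheses on the force $\bF$ from \eqref{eq:residual}, with $\bu_0=\bu$. Between the boundary layers, where $\pm w>0$, we have
\[
\pm\left(\Ra\,T-\frac{dp^\pm}{dz}\right)\ge\beta g.
\]
By \eqref{eq:forces}, the other terms in $\bF$ have a total magnitude of at most $g$. So $|\bF|\ge g$, and $\bF$ is within the angle $\alpha/2$ of $\pm\be_z$. The same angle bound holds for $\bu$, so the hypotheses hold there.

In a U-turn, $-\nabla p_0$ is a positive multiple of $\bu$ if $P_0>0$, and its magnitude is comparable to $P_0/\delta$. The other terms in $\bF$ are bounded by $\Ra+g$. The hypotheses therefore hold there too, provided that
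\begin{equation}\label{eq:needed}
P_0\ge C\left(\frac{\Ra}U+U^2+\frac{U^2}{\Pra}\right)
\end{equation}
for a large enough numerical constant $C$. On the other hand, Lemma \ref{lem:head} and \eqref{eq:loss} give
\[
P_0\ge\frac\theta{512}\,\Ra-C'U^2\left(1+\frac n{\Pra}\right).
\]
If $U\le\Ra$, then $n\lesssim\log\log\Ra$. Hence there are numerical constants $m_0$ and $c_1>0$ such that both lemmas and \eqref{eq:needed} hold whenever $m\ge m_0$ and
\[
U=\theta\,4^m\le U_*:=c_1\min\left\{1,\sqrt{\frac{\Pra}{\log\log\Ra}}\right\}\Ra^{1/2}.
\]

If $U_*<\theta\,4^{m_0}$, the motionless solution with $\Nu=1$ already obeys the claimed bound for a small enough $c$. Otherwise, take the largest admissible $m$, so that $U\ge U_*/4$. Proposition \ref{prop:realize} provides obstacles of arbitrarily small volume and a steady solution of \eqref{eq:boussinesq} whose temperature is as close as we like to $T[\bu]$ in $H^1$. By \eqref{eq:flux} and Lemma \ref{lem:flux}, we can arrange that its Nusselt number is at least $\theta U/128\ge\theta U_*/512$. This proves the theorem.
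\end{proof}

\end{document}
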